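\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\d}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Transport of the Polaron at positive temperature]{Transport of the Polaron at positive temperature: delocalization for every coupling and infinite mobility in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Fr\"ohlich \emph{Polaron} in a crystal at positive temperature, and the mean square displacement
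$$
M(t)=\big\langle |x(t)-x(0)|^2\big\rangle
$$
of its electron in real time. Optical phonons do not propagate, so the electron moves in a random medium of infinite memory, which could conceivably keep $M$ bounded. We prove that this never happens. For every coupling constant, every temperature and every $\gamma<2/5$,
$$
\frac1T\int_0^T M(t)\,\d t\ \ge\ c\,T^{\gamma}\qquad\text{for large }T,
$$
uniformly in the ultraviolet cutoff. With a fixed Debye cutoff, in any dimension $d$, the bound holds with $\gamma=4/(d+2)$. As a corollary, the mobility is bounded away from zero in two dimensions. In one dimension the Polaron is superdiffusive and its mobility is infinite, in contrast with the prediction of kinetic theory. The proof combines local conservation of momentum with an entropy inequality and with estimates on the Polaron path measure.
\end{abstract}

\maketitle

\section{Motivation and physical background.}

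An electron in an ionic crystal displaces the ions around it. The electron together with this displacement is called the \emph{Polaron}. Fr\"ohlich's Hamiltonian for it is
\begin{equation}\label{frohlich}
H=\frac12p^2+\int_{\R^3}a^*(k)a(k)\,\d k+\frac{\sqrt\alpha}{\sqrt2\,\pi}\int_{\R^3}\frac{\d k}{|k|}\big[\e^{ik\cdot x}a(k)+\e^{-ik\cdot x}a^*(k)\big].
\end{equation}
Here $x$ and $p$ are the position and momentum of the electron, $a^*(k)$ and $a(k)$ create and annihilate phonons, and $\alpha>0$ is the coupling constant. The oldest question about the model, going back to Landau, is whether the lattice can trap the electron, and if it cannot, how fast the electron moves; see \cite{GL91}. Two quantities are used to answer it: the \emph{effective mass} at zero temperature and the \emph{mobility} at positive temperature.

The effective mass is by now well understood. Spohn \cite{Sp87} related it to the diffusion constant of a self-attracting Brownian path. Mukherjee and Varadhan \cite{MV20} represented the law of that path, the \emph{Polaron measure}, as a mixture of Gaussian measures and proved a central limit theorem for it; see also \cite{BP22}. The limiting variance is positive and equals the inverse mass \cite{DS20}, so at zero temperature the Polaron is mobile for every $\alpha$. The growth of the mass like $\alpha^4$ was proved in \cite{BMSV23,BS24,Br24}, and the shape of the energy-momentum relation was determined in \cite{Po23,Sc26}.

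The mobility is a property of the motion in real time, and much less is known about it. All phonons in \eqref{frohlich} have the same frequency, so their group velocity is zero. In a warm crystal the electron therefore sees a random potential which returns to the same values after each period, apart from the changes that the electron itself makes. This resembles the setting of Anderson localization. It suggests that the electron might stay forever near its starting point, at least at strong coupling or in low dimension. On the other hand, the variational theory of Feynman, Hellwarth, Iddings and Platzman \cite{FHIP62} and the kinetic theory of Kadanoff \cite{Ka63} predict a positive and finite mobility. Theories of this kind give the same qualitative answer in other dimensions \cite{PD87,De16}. To our knowledge, it was not known for any fixed coupling and temperature whether the mean square displacement is unbounded.

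The aim of this article is to prove power law lower bounds on the displacement at every coupling and every temperature. They exclude localization of the equilibrium state. In one dimension they exclude diffusion as well, because the electron is too fast.

\section{The Polaron at positive temperature and its large time behavior.}

\subsection{The model.}\label{sec-model}
Fix a dimension $d\ge1$ and an inverse temperature $\beta\in(0,\infty)$. The coupling is described by an even function $v:\R^d\to\R$ with $v(0)=0$. We assume that $v$ is $C^2$ away from the origin, vanishes for $|k|\ge\Lambda$, and satisfies
\begin{equation}\label{symbol}
|v(k)|+|k|\,|\nabla v(k)|+|k|^2\,|\nabla^2v(k)|\le A\,|k|^{-(d-1)/2}.
\end{equation}
The power on the right is that of the Fr\"ohlich coupling in dimension $d$. We treat two cases together.
\begin{itemize}
\item[(D)] \emph{Debye cutoff.} The dimension is arbitrary and $v$ is fixed. Constants may depend on $d,\beta,A$ and $\Lambda$.
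\item[(F)] \emph{The Fr\"ohlich model \eqref{frohlich}.} Here $d=3$ and $v(k)=\frac{\sqrt\alpha}{\sqrt2\pi|k|}\zeta(k/\Lambda)$, where $\zeta$ is a fixed smooth radial function, supported in the unit ball and equal to $1$ near $0$. Constants may depend on $\alpha,\beta$ and $\zeta$, but \emph{not} on $\Lambda\ge1$.
\end{itemize}

The electron moves in $\R^d$. The phonon field has period $L$, which will tend to infinity. Let $\Gamma$ be the finite set of $k\in\frac{2\pi}L\Z^d$ with $|k|\le\Lambda+2$. (The modes with $v(k)=0$ are uncoupled and are included only for convenience.) We write $\int_\Gamma\d k$ for $(2\pi/L)^d\sum_{k\in\Gamma}$. Let $\mathcal F$ be the bosonic Fock space over $\mathfrak h=\ell^2(\Gamma)$, with number operator $N$. On $L^2(\R^d)\otimes\mathcal F$ we set
\begin{equation}\label{H}
H=\tfrac12p^2+N+a(u_x)+a^*(u_x),\qquad u_x(k)=(2\pi/L)^{d/2}\,v(k)\,\e^{-ik\cdot x}.
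\end{equation}

We call an operator \emph{periodic} if it commutes with the translations of the electron by $L\Z^d$. Its trace per cell is $\Tr B=\tr(\one_QB\one_Q)$, where $Q=[0,L)^d$. By the Bloch--Floquet decomposition, $\Tr$ is an average of ordinary traces over the quasi-momentum. The Gibbs state is
$$
\langle B\rangle=\Tr(\rho B),\qquad \rho=Z^{-1}\e^{-\beta H},\qquad Z=\Tr\e^{-\beta H},\qquad\text{and we put }\ \xi=\rho^{1/2}.
$$
We write $B(t)=\e^{itH}B\e^{-itH}$ and $\dot B=i[H,B]$. Since $x(t)-x=\int_0^tp(s)\,\d s$ is periodic, we may define
$$
M_L(t)=\big\langle|x(t)-x|^2\big\rangle,\qquad \overline M(T)=\liminf_{L\to\infty}\frac1T\int_0^TM_L(t)\,\d t .
$$
The regularized Green--Kubo integral is
\begin{equation}\label{GK}
\mathcal D(\eta)=\liminf_{L\to\infty}\frac1d\int_0^\infty\e^{-\eta t}\,\mathrm{Re}\langle p(t)\cdot p\rangle\,\d t
=\liminf_{L\to\infty}\frac{\eta^2}{2d}\int_0^\infty\e^{-\eta t}M_L(t)\,\d t .
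\end{equation}
By the Einstein relation, the mobility is the limit of $\beta\mathcal D(\eta)$ as $\eta\downarrow0$.

We also need a probability distribution for the displacement. Let $A_t(z,y)$ be the integral kernel of $\e^{-itH}\xi$ in the electron variable; it takes values in the Hilbert--Schmidt operators on $\mathcal F$. Then $\|A_t(z,y)\|_{\rm HS}^2\,\d z\,\d y$ is a probability measure on $\R^d\times Q$, and we let $\mu_t$ be the law of $z-y$. By translation invariance, $y$ is uniform and independent of $z-y$. Thus, if $w\ge0$ is a periodic function and the system is prepared in the state proportional to $\xi\,w(x)\,\xi$, the density of the electron at time $t$ is proportional to $w*\mu_t$.

\subsection{The displacement for large times.}
The discussion above leads to three questions.
\begin{itemize}
\item Is the displacement unbounded, for every coupling and every temperature?
\item Is the mobility positive?
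\item Is it finite, as the standard theories predict?
\end{itemize}
We show that, for large $T$,
\begin{equation}\label{announce}
\overline M(T)\ge c\,T^{4/(d+2)}\quad\text{in case (D)},\qquad\quad \overline M(T)\ge c\,T^{\gamma}\ \ \text{for any }\gamma<\tfrac25\quad\text{in case (F)}.
\end{equation}
So the answer to the first question is always yes. In case (D) the answer to the second is yes for $d\le2$, and the answer to the third is no for $d=1$. The bounds are not produced by rare fast excursions: distances of the same order, up to a logarithm, are reached with probability bounded away from zero. The precise statements are Theorems \ref{thmD}, \ref{thmF} and \ref{thmP} and Corollary \ref{corGK}.

\subsection{Existing methods for a particle in a thermal field.}
Erd\H os \cite{Er02} derived a linear Boltzmann equation for an electron coupled to dispersive phonons, in a limit where the coupling tends to zero as time grows. De Roeck and Fr\"ohlich \cite{DF11} and De Roeck and Kupiainen \cite{DK13} proved diffusion at fixed small coupling for a heavy lattice particle with internal states, in $d\ge4$ and $d\ge3$ respectively. These works use a small parameter and the decay in time of the correlations of the free field. In \eqref{H} the coupling is arbitrary, and those correlations are periodic in time.

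A second group of methods bounds transport from below by means of conserved quantities. It starts with Mazur's inequality \cite{Ma69}. Prosen \cite{Pr14} extended it to diffusion constants. Doyon \cite{Do22} extended it to superdiffusive exponents, under hypotheses on the decay of correlations. We take from these works the idea of restricting a conserved quantity to a region that grows with time. It is also a familiar principle that conservation of momentum makes transport anomalous in one dimension \cite{NR02}. For a single electron in an infinite crystal, however, Mazur's bound is zero. Restricting the momentum to a region of ballistic size $T$ would give no more than $\overline M(T)\gtrsim T^{2-d}$. The main point below is that the momentum can be restricted to a region of size $\overline M(T)^{1/2}$, without any hypothesis on the dynamics.

\subsection{An outline of the proof.}
The idea is that a thermal electron exerts a pressure. Prepare it in a ball of radius $R$, in equilibrium with the field. Let $\varphi$ be a function of size $R$ which behaves like the coordinate $z_1$ in the ball and decays outside. Let $\Pi$ be the first component of the momentum density of the whole system, integrated against $\varphi$. Phonons carry momentum but do not move, so only the electron transports momentum. As long as it stays in the ball, the ideal gas law gives
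\begin{equation}\label{heur1}
\frac{\d}{\d t}\,\big(\text{expectation of }\Pi\big)\ \approx\ \frac{\rm const}{\beta}.
\end{equation}
The momentum of the electron stays of order one, so this growth takes place in the field. But the state has only a bounded amount of relative entropy to spend. In equilibrium, $\Pi$ is a sum of about $R^d$ nearly independent terms of size $R$. Hence
\begin{equation}\label{heur2}
\big|\text{expectation of }\Pi\big|\ \lesssim\ R^{1+d/2}
\end{equation}
for as long as the electron stays in the ball. Comparing \eqref{heur1} with \eqref{heur2}, it must start to leave by time $R^{1+d/2}$. This is \eqref{announce} in case (D). We use the entropy inequality here in the manner familiar from hydrodynamic limits \cite{GPV88}.

Both steps need only \emph{equilibrium} estimates, which we obtain from the Polaron measure on loops. In case (F) the local momentum of the field has infinite variance. We then keep only phonons with $|k|\le K$, and show that the others act with a force of size at most $K^{-1+\varepsilon}$ at low frequencies. Taking $K$ slightly larger than $R$ costs a factor of two in the exponent.

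\begin{remark}[What is not proved]
In three dimensions $M(t)$ is expected to grow linearly. Our exponents there, $4/5$ in case (D) and any $\gamma<2/5$ in case (F), fall short of this, and positivity of the mobility in $d=3$ remains open. We prove no upper bounds. We also do not exclude that some part of the equilibrium state stays localized while the rest spreads.
\end{remark}

\begin{remark}[The role of the hypotheses]
We use that the phonon frequency is constant and that the model is invariant under all translations. The proof does not apply to lattice models, where momentum is not conserved.
\end{remark}

\noindent\emph{Organization of the rest of the article.} Section \ref{sec-gibbs} expresses the equilibrium quantities that we need through the Polaron measure. Section \ref{sec-mom} contains the rigorous forms of \eqref{heur1} and \eqref{heur2}. The main results are stated and proved in Section \ref{sec-main}. Section \ref{sec-outlook} discusses the exponents that we expect to be the true ones. The Appendix contains the path integral estimates that are needed only in case (F).

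\section{The Gibbs state and the Polaron measure on loops.}\label{sec-gibbs}

In case (F) we fix an exponent $\theta\in(1,2)$, on which constants may depend. Constants never depend on $L$, on time, or on the parameters $R,K,q$ introduced below. ``For large $L$'' means for $L\ge L_0$, where $L_0$ may depend on $\Lambda$, $R$ and $K$, but not on $q$ or on time.

Each Bloch fiber of $H$ has compact resolvent, since $\Gamma$ is finite. Polynomials in $p$, $a$ and $a^*$ with smooth periodic coefficients are bounded by powers of $H$. So the traces below converge absolutely, and commutators may be computed algebraically. Conjugation by a joint translation of electron and field preserves $H$ and $\Tr$.

\subsection{Three inner products.}
In a Bloch fiber, let $E_i$ be the eigenvalues of $H$, let $\rho_i=Z^{-1}\e^{-\beta E_i}$, and let $B_{ij}$ be the matrix of $B$ in the eigenbasis. Sums over $i,j$ always include the average over the fibers. With $r=r_{ij}=\beta(E_i-E_j)/2$, define
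$$
\langle A,B\rangle_\bullet=\sum_{i,j}\overline{A_{ij}}\,B_{ij}\,\sqrt{\rho_i\rho_j}\;m_\bullet(r),\qquad
m_{\rm g}=1,\quad m_{\rm d}=\frac{\sinh r}r,\quad m_{\rm a}=\cosh r .
$$
The weights are the geometric, logarithmic and arithmetic means of $\rho_i$ and $\rho_j$, and the second product is the Duhamel two-point function \cite{DLS78}. All three are invariant under the dynamics. We have $\|B\|_{\rm g}\le\|B\|_{\rm a}$ and
\begin{equation}\label{products}
\langle A,B\rangle_{\rm g}=\Tr(\xi A^*\xi B),\qquad \|B\|_{\rm a}^2=\tfrac12\langle B^*B+BB^*\rangle,\qquad
\langle A,\dot B\rangle_{\rm d}=\frac i\beta\big\langle[A^*,B]\big\rangle .
\end{equation}
We measure how far $B$ is from being conserved by the seminorm
$$
\|B\|_*^2=\sum_{i,j}|B_{ij}|^2\sqrt{\rho_i\rho_j}\;\frac{\sinh r}r\,\frac{r^2}{r^2+\pi^2}.
$$

\begin{lemma}\label{lem-norms}
For periodic operators $A$ and $B$,
$$
\|\dot B\|_{\rm g}\le C\|B\|_*,\qquad
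\big|\langle A,\dot B\rangle_{\rm d}-\langle A,\dot B\rangle_{\rm g}\big|\le C\|\dot A\|_{\rm a}\|B\|_*,\qquad
\|B\|_*^2\le C\big\langle[B^*,[H,B]]\big\rangle .
$$
\end{lemma}

\begin{proof}
We have $\dot B_{ij}=(2ir/\beta)B_{ij}$. The first bound follows from $r^2+\pi^2\le C\sinh r/r$. For the second, move the factor $r$ from $B$ to $A$, and use the Cauchy--Schwarz inequality together with
$$
\Big(\frac{\sinh r}r-1\Big)^2\le C\cosh r\,\frac{\sinh r}r\,\frac{r^2}{r^2+\pi^2}.
$$
For the third, $\|B\|_*\le C\|\dot B\|_{\rm d}$ and $\langle[B^*,[H,B]]\rangle=\beta\|\dot B\|_{\rm d}^2$.
\end{proof}

\subsection{The path integral.}
Let $\P$ be the law of a Brownian loop $\omega$ of duration $\beta$ in $\R^d$, whose base point is uniform on $Q$. Let $\Omega$ be a positive definite matrix on $\mathfrak h$. Let $f_{s,x}\in\mathfrak h$ and $U(x)\in\R$ be continuous, and periodic in $x$. The Feynman--Kac formula and Feynman's formula for forced oscillators \cite{F72} give
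\begin{equation}\label{FK}
\begin{aligned}
&\Tr\,\mathrm{T}\!\exp\Big(-\int_0^\beta\big[\tfrac12p^2+\d\Gamma(\Omega)+a(f_{s,x})+a^*(f_{s,x})+\beta^{-1}U(x)\big]\d s\Big)\\
&\quad=\frac{L^d(2\pi\beta)^{-d/2}}{\det(1-\e^{-\beta\Omega})}\;
\E\exp\Big(\int_0^\beta\!\!\int_0^\beta\big\langle f_{s,\omega_s},G_\Omega(s-s')f_{s',\omega_{s'}}\big\rangle\,\d s\,\d s'-\frac1\beta\int_0^\beta U(\omega_s)\,\d s\Big).
\end{aligned}
\end{equation}
Here $\mathrm T$ denotes time ordering, $\d\Gamma$ is second quantization, and $G_\Omega(s)=\e^{-s\Omega}(1-\e^{-\beta\Omega})^{-1}$ for $0<s<\beta$, extended periodically.

Call $f\in\mathfrak h$ \emph{real} if $f(-k)=\overline{f(k)}$; the vectors $u_x$ are real. If $\Omega=1$ and all $f_{s,x}$ are real, their inner products are real, and $G_1$ may be replaced by $W/2$, where
$$
W(s)=\frac{\cosh(s-\beta/2)}{\sinh(\beta/2)}\quad(0\le s\le\beta),\qquad\text{extended periodically.}
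$$
For the Hamiltonian \eqref{H} the exponent is therefore
$$
\cS(\omega)=\frac12\int_0^\beta\!\!\int_0^\beta W(s-s')\int_\Gamma v(k)^2\,\e^{ik\cdot(\omega_s-\omega_{s'})}\,\d k\,\d s\,\d s' .
$$
It is nonnegative, because $W$ has positive Fourier coefficients. The measure $\widehat\P=\e^{\cS}\P/\E[\e^{\cS}]$ is the Polaron measure at positive temperature. Under it the base point is uniform and independent of the increments, and the increments are stationary on the circle. We put
$$
\chi_s(k)=\widehat\E\big[\e^{ik\cdot(\omega_s-\omega_0)}\big],\qquad \ell(s)=\operatorname{dist}(s,\beta\Z).
$$

\begin{lemma}\label{lem-static}
We have $0\le\chi_s(k)\le1$. For large $L$,
\begin{align}
\langle p^2\rangle+\widehat\E\,|\omega_{\beta/2}-\omega_0|^2&\le C,\label{st1}\\
\int_0^\beta\!\int_\Gamma\one_{\{|k|\ge1\}}\,|k|^{1-d}\,\chi_s(k)\,\d k\,\d s&\le C.\label{st2}
\end{align}
In case (F) we also have, for $K\ge2$ and large $L$,
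\begin{equation}\label{st3}
\int_0^\beta\ell(s)^2\int_\Gamma\one_{\{|k|\ge K-1\}}\,\chi_s(k)\,\d k\,\d s\le CK^{-\theta}.
\end{equation}
\end{lemma}

\begin{proof}
As in \cite{MV20}, expand $\e^{\cS}$ in a power series. Since $W\ge0$ and $v^2\ge0$, this writes $\chi_s(k)$ as a positive mixture of characteristic functions of centered Gaussian variables. So $\chi_s(k)\ge0$.

By the Peierls--Bogoliubov inequality, \eqref{FK}, and $\cS\ge0$,
\begin{equation}\label{PB}
\frac\beta4\langle p^2\rangle\le\log\frac{\Tr\e^{-\beta(H-p^2/4)}}Z\le\log\Big(2^{d/2}\,\E\big[\e^{\cS(\omega/\sqrt2)}\big]\Big).
\end{equation}
In case (D) we have $0\le\cS\le C$, and \eqref{st1} and \eqref{st2} follow. Case (F) is treated in the Appendix.
\end{proof}

The next lemma bounds the seminorm of a one-phonon observable by a path integral.

\begin{lemma}\label{lem-twist}
Let $h$ be a Hermitian matrix on $\mathfrak h$ such that $ih$ maps real vectors to real vectors. Then
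$$
\|\d\Gamma(h)\|_*^2\le C\int_0^\beta\ell(s)^2\int_\Gamma v(k)^2\,(h^2)_{kk}\,\chi_s(k)\,\d k\,\d s .
$$
\end{lemma}

\begin{proof}
Put $B=\d\Gamma(h)$ and $g(s)=\cos(2\pi s/\beta)$. Let $Z(\lambda)$ be the trace of the time-ordered exponential of $-\int_0^\beta H_\lambda(s)\,\d s$, where
$$
H_\lambda(s)=\e^{i\lambda g(s)B}H\e^{-i\lambda g(s)B}=H-\lambda g(s)\dot B+\tfrac12\lambda^2g(s)^2[B,[H,B]]+O(\lambda^3).
$$
We compute $Z''(0)$ in two ways. First, by the Dyson expansion,
$$
\begin{aligned}
\frac{Z''(0)}Z&=\frac\beta2\int_0^\beta g(s)\,\big\langle\e^{sH}\dot B\e^{-sH}\dot B\big\rangle\,\d s-\frac\beta2\big\langle[B,[H,B]]\big\rangle\\
&=\frac{\beta^2}2\sum_{i,j}|\dot B_{ij}|^2\sqrt{\rho_i\rho_j}\,\frac{\sinh r}r\Big(\frac{r^2}{r^2+\pi^2}-1\Big)=-2\pi^2\|B\|_*^2 .
\end{aligned}
$$
Second, $H_\lambda(s)$ is obtained from $H$ by replacing $u_x$ with the real vector $\e^{i\lambda g(s)h}u_x$. By \eqref{FK}, $Z(\lambda)/Z=\widehat\E[\e^{\cS_\lambda-\cS}]$, with the real exponent
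$$
\cS_\lambda=\frac12\iint W(s-s')\big\langle u_{\omega_s},\e^{i\lambda(g(s')-g(s))h}u_{\omega_{s'}}\big\rangle\,\d s\,\d s' .
$$
Hence $Z''(0)/Z=\widehat\E[\cS_0''+(\cS_0')^2]\ge\widehat\E[\cS_0'']$, and so
$$
2\pi^2\|B\|_*^2\le\frac12\iint W(s-s')\big(g(s)-g(s')\big)^2\,\widehat\E\big\langle u_{\omega_s},h^2u_{\omega_{s'}}\big\rangle\,\d s\,\d s' .
$$
Averaging over the base point removes the off-diagonal entries of $h^2$. What remains of the expectation is $\int_\Gamma v^2(h^2)_{kk}\chi_{s-s'}(k)\,\d k$. Finally, $|g(s)-g(s')|\le C\ell(s-s')$.
\end{proof}

\subsection{The displacement.}
For $q\in\frac{2\pi}L\Z^d$ let $e_q=\e^{iq\cdot x}$. Given a length $R\ge2$, we use two measures of the displacement on that scale:
$$
\delta_t=\Big(\int\min\big(1,|y|/R\big)^2\,\mu_t(\d y)\Big)^{1/2},\qquad \kappa_t=\int\log\big(1+|y|/R\big)\,\mu_t(\d y).
$$

\begin{lemma}\label{lem-disp}
For large $L$ and $|q|\le1/R$,
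\begin{equation}\label{disp}
\Big(\int|y|^2\mu_t(\d y)\Big)^{1/2}\le M_L(t)^{1/2}+C,\qquad\quad \|e_q(t)-e_q\|_{\rm g}\le C\big(\delta_t+R^{-1}\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $\|B\|_2^2=\Tr B^*B$. The commutator $[x,\e^{-itH}\xi]$ has kernel $(z-y)A_t(z,y)$, so its norm is the left side of the first inequality. It equals $\e^{-itH}\big((x(t)-x)\xi+[x,\xi]\big)$. By the path integral, $\mu_0$ is the law of $\omega_{\beta/2}-\omega_0$ under $\widehat\P$, so $\|[x,\xi]\|_2\le C$ by \eqref{st1}. This proves the first inequality, and also $\delta_0\le C/R$.

In the same way,
$$
\|e_q(t)\xi-\xi e_q\|_2^2=\big\|[e_q,\e^{-itH}\xi]\big\|_2^2=\int|\e^{iq\cdot y}-1|^2\mu_t(\d y)\le4\delta_t^2 .
$$
Using this at times $t$ and $0$ gives $\|(e_q(t)-e_q)\xi\|_2\le2\delta_t+2\delta_0$. The same holds for $-q$. By \eqref{products}, this bounds $\|e_q(t)-e_q\|_{\rm a}$, and hence $\|e_q(t)-e_q\|_{\rm g}$.
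\end{proof}

\section{Some estimates on the local momentum.}\label{sec-mom}

Let $q\in\frac{2\pi}L\Z^d$ with $|q|\le1$, and let $2\le K\le\infty$. Denote by $(\mathsf e_k)_{k\in\Gamma}$ the standard basis of $\mathfrak h$. Define a matrix $h_q^K$ by
$$
h_q^K\mathsf e_k=(k_1+q_1/2)\,\mathsf e_{k+q}\quad\text{if }k+q\in\Gamma\text{ and }|k|,|k+q|\le K,\qquad h^K_q\mathsf e_k=0\quad\text{otherwise}.
$$
The Fourier modes of the first component of the momentum density are
$$
\Pi_q^K=j_q+\d\Gamma(h_q^K),\qquad j_q=\tfrac12(p_1e_q+e_qp_1).
$$
Note that $(\Pi_q^K)^*=\Pi_{-q}^K$, and that $\Pi_q^K$ transforms under joint translations in the same way as $e_q$.

\subsection{Local conservation of momentum.}

\begin{theorem}\label{thm-cons}
For large $L$ we have $\|\Pi_q^\infty\|_*\le C|q|$. In case (F) we also have $\|\Pi_q^\infty-\Pi_q^K\|_*\le CK^{-\theta/2}$.
\end{theorem}

\begin{proof}
\textbf{Step 1: all phonons.} Write $\Pi_q=\Pi_q^\infty$. By Lemma \ref{lem-norms} it suffices to show that $\langle[\Pi_{-q},[H,\Pi_q]]\rangle\le C|q|^2$. The term $N$ commutes with $\Pi_q$; this is where the constant phonon frequency is used. For the kinetic energy,
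$$
[\tfrac12p^2,\Pi_q]=\e^{iq\cdot x/2}\,(q\cdot p)\,p_1\,\e^{iq\cdot x/2},\qquad
\big[\Pi_{-q},[\tfrac12p^2,\Pi_q]\big]=F(p+q/2)-F(p-q/2),
$$
where $F(p)=(q\cdot p)p_1^2$. The last operator is bounded by $C|q|^2(p^2+1)$, so its expectation is at most $C|q|^2$ by \eqref{st1}.

For the interaction, put $\mathbf a[f]=(2\pi/L)^{d/2}\sum_kf(k)\e^{ik\cdot x}a_k$, so that $a(u_x)=\mathbf a[v]$. If $f$ vanishes for $|k|>\Lambda+1$, then
$$
\big[e_{q'}\mathbf a[f],\Pi_q\big]=e_{q'+q}\,\mathbf a[f'],\qquad f'(k)=(k_1+q_1/2)f(k+q)-(k_1+q_1')f(k).
$$
Applying this twice gives $[[\mathbf a[v],\Pi_q],\Pi_{-q}]=\mathbf a[\tilde v]$, where
$$
\tilde v(k)=\big(2k_1^2+\tfrac14q_1^2\big)v(k)-\sum_\pm\big(k_1^2\pm\tfrac32k_1q_1+\tfrac12q_1^2\big)\,v(k\pm q).
$$
The function $\tilde v$ is real, even in $k$ and even in $q$. So the interaction contributes $-\mathbf a[\tilde v]-\mathbf a[\tilde v]^*$ to the double commutator. Replacing $v$ by $v+\lambda\tilde v$ in \eqref{FK} and differentiating at $\lambda=0$, we find
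\begin{equation}\label{field}
-\big\langle\mathbf a[\tilde v]+\mathbf a[\tilde v]^*\big\rangle=\int_0^\beta W(s)\int_\Gamma\tilde v(k)\,v(k)\,\chi_s(k)\,\d k\,\d s .
\end{equation}
For $|k|\ge2|q|$, Taylor's formula and \eqref{symbol} give $|\tilde v(k)|\le C|q|^2|k|^{-(d-1)/2}$. For $|k|<2|q|$, each coefficient in the definition of $\tilde v$ is $O(|q|^2)$. Also, \eqref{symbol} implies
\begin{equation}\label{riemann}
\int_\Gamma\one_{\{|k|\le K\}}\,v(k)^2\,\d k\le CK .
\end{equation}
So the part of \eqref{field} with $|k|\le2$ is $O(|q|^2)$, by the Cauchy--Schwarz inequality and $|\chi_s|\le1$. The part with $|k|>2$ is $O(|q|^2)$, by $\chi_s\ge0$ and \eqref{st2}.

\textbf{Step 2: the phonons above $K$.} Let $b_q=h_q^\infty-h_q^K$, so that $b_q^*=b_{-q}$. If $\mathcal C$ is the conjugation $(\mathcal Cf)(k)=\overline{f(-k)}$, then $\mathcal Cb_q\mathcal C=-b_{-q}$. Hence both $h=b_q+b_{-q}$ and $h=i(b_q-b_{-q})$ satisfy the hypothesis of Lemma \ref{lem-twist}. For each of them,
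$$
(h^2)_{kk}=\|h\mathsf e_k\|^2\le C|k|^2\,\one_{\{|k|\ge K-1\}} .
$$
In case (F) the function $|k|^2v(k)^2$ is bounded. Lemma \ref{lem-twist} and \eqref{st3} now give the claim.
\end{proof}

From now on we tie $K$ to the length $R\ge2$ by setting
\begin{equation}\label{K}
K=\Lambda+2\quad\text{in case (D)},\qquad\qquad K=R^{2/\theta}\quad\text{in case (F)},
\end{equation}
and we write $\Pi_q=\Pi_q^K$. In case (D) this equals $\Pi_q^\infty$. In both cases, Theorem \ref{thm-cons} gives
\begin{equation}\label{small}
\|\Pi_q\|_*\le C/R\qquad\text{for }|q|\le1/R\text{ and large }L .
\end{equation}
The following corollary is the ideal gas law \eqref{heur1}.

\begin{corollary}\label{cor-pressure}
For large $L$, $|q|\le1/R$ and all $t$,
$$
\Big|\frac{\d}{\d t}\big\langle e_q,\Pi_q(t)\big\rangle_{\rm g}-\frac{iq_1}\beta\Big|\le\frac CR\big(\delta_t+R^{-1}\big).
$$
\end{corollary}

\begin{proof}
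The derivative equals $\langle e_q(-t),\dot\Pi_q\rangle_{\rm g}$. Since $[e_q^*,\Pi_q]=[e_q^*,j_q]=q_1$, the last identity in \eqref{products} gives $\langle e_q,\dot\Pi_q\rangle_{\rm d}=iq_1/\beta$. By Lemma \ref{lem-norms}, the difference is at most
$$
\|e_q(-t)-e_q\|_{\rm g}\,\|\dot\Pi_q\|_{\rm g}+C\|\dot e_q\|_{\rm a}\|\Pi_q\|_*\le C\big(\|e_q(t)-e_q\|_{\rm g}+\|\dot e_q\|_{\rm a}\big)\|\Pi_q\|_* .
$$
Now $\dot e_q=ie_q\,q\cdot(p+q/2)$, so $\|\dot e_q\|_{\rm a}\le C/R$ by \eqref{st1}. It remains to use \eqref{disp} and \eqref{small}.
\end{proof}

\subsection{An entropy bound on the momentum of the field.}\label{sec-entropy}
Fix an even Schwartz function $w^0\ge0$ with integral $1$, whose Fourier transform $\widehat w(k)=\int w^0(x)\e^{-ik\cdot x}\d x$ is supported in the unit ball. For $L\ge R$, define
$$
w(x)=\sum_{n\in\Z^d}w^0\Big(\frac{x+Ln}R\Big)=\sum_q(R/L)^d\,\widehat w(Rq)\,\e^{iq\cdot x}.
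$$
Then $0\le w\le C$ and $\langle w(x)\rangle=(R/L)^d$. The electron is prepared on the scale $R$ and evolved, which gives the states
\begin{equation}\label{sigma}
\sigma_t=(L/R)^d\,\e^{-itH}\,\xi\,w(x)\,\xi\,\e^{itH},\qquad \Tr\sigma_t=1,\qquad \sigma_t\le C(L/R)^d\rho .
\end{equation}
We write $\sigma_t(B)=\Tr(\sigma_tB)$. By translation invariance and \eqref{products},
\begin{equation}\label{modes}
\sigma_t(\Pi_q)=\widehat w(Rq)\,\big\langle e_q,\Pi_q(t)\big\rangle_{\rm g},\qquad\qquad\sigma_t(p^2)=\langle p^2\rangle .
\end{equation}
Our test function is $\varphi=-R^2\partial_1w$. Its Fourier coefficients are $\varphi_q=-iR^2q_1(R/L)^d\widehat w(Rq)$. They vanish at $q=0$ and for $|q|>1/R$, and they satisfy
\begin{equation}\label{phi}
\sum_q|\varphi_q|\le CR,\qquad\qquad\sum_q|\varphi_q|^2\le CR^{d+2}L^{-d}.
\end{equation}
The local momentum is the symmetric operator
$$
\Pi=\sum_q\varphi_q\Pi_q=\tfrac12\big(p_1\varphi(x)+\varphi(x)p_1\big)+\d\Gamma(h),\qquad h=\sum_q\varphi_qh_q^K .
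$$

\begin{theorem}\label{thm-entropy}
For large $L$ and all $t$,
$$
|\sigma_t(\Pi)|\le C\,(RK)^{1+d/2}\,(1+\kappa_t).
$$
\end{theorem}

\begin{proof}
\textbf{Step 1: the electron.} Its contribution is at most $\|\varphi\|_\infty\,\sigma_t(p^2)^{1/2}\le CR$, by \eqref{modes}, \eqref{phi} and \eqref{st1}.

\textbf{Step 2: a tilted partition function.} The matrix $h$ is Hermitian and acts only on modes with $|k|\le K$. There are at most $C(KL)^d$ of these. By \eqref{phi},
$$
\tr h=0,\qquad\|h\|\le CRK,\qquad\tr h^2\le C(RK)^{d+2}.
$$
Let $\lambda=\pm c\,(RK)^{-1-d/2}$, with $c$ so small that $\|\lambda h\|\le\beta/2$. Let
$$
U(x)=(d+1)\log\big(1+R^{-1}\operatorname{dist}(x,L\Z^d)\big).
$$
We claim that
\begin{equation}\label{tilt}
\Tr\e^{-\beta H+\lambda\,\d\Gamma(h)-U(x)}\le C\,(R/L)^d\,Z .
\end{equation}
To see this, apply \eqref{FK} with $\Omega=1-\lambda h/\beta$. By Taylor's formula in the eigenvalues of $h$,
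$$
\log\frac{\det(1-\e^{-\beta}\one)}{\det(1-\e^{-\beta\Omega})}\le\frac{\lambda\tr h}{\e^\beta-1}+C\lambda^2\tr h^2\le C .
$$
The matrix $G_\Omega(s)-G_1(s)$ has norm at most $C\|\lambda h\|$ and acts only on modes with $|k|\le K$. So, for every loop, the double integral in \eqref{FK} differs from $\cS(\omega)$ by at most
$$
C\,(RK)^{-d/2}\int_\Gamma\one_{\{|k|\le K\}}\,v(k)^2\,\d k\le C .
$$
In case (D) this holds because the integral is bounded. In case (F) it follows from \eqref{riemann} and $d=3$. Finally, $\cS$ does not depend on the base point. By Jensen's inequality, the average of $\exp(-\beta^{-1}\int_0^\beta U(\omega_s)\d s)$ over the base point is at most $L^{-d}\int_Q\e^{-U}\le C(R/L)^d$. This proves \eqref{tilt}.

\textbf{Step 3: the entropy inequality.} By the Gibbs variational principle, applied with $B=\lambda\,\d\Gamma(h)-U(x)$,
$$
\sigma_t(B)\le\Tr\sigma_t(\log\sigma_t-\log\rho)+\log\Tr\e^{\log\rho+B}.
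$$
By \eqref{sigma} and the operator monotonicity of the logarithm, the first term on the right is at most $C+d\log(L/R)$. By \eqref{tilt}, the second is at most $C-d\log(L/R)$. The volume cancels, and the two signs of $\lambda$ give
$$
|\lambda|\,\big|\sigma_t(\d\Gamma(h))\big|\le C+\sigma_t(U).
$$
The density of the electron in the state $\sigma_t$ is $R^{-d}\,w*\mu_t$ on $Q$. Moreover $U(x+y)\le U(x)+(d+1)\log(1+|y|/R)$, and $R^{-d}\int_QwU\le C$. Hence $\sigma_t(U)\le C+(d+1)\kappa_t$, which completes the proof.
\end{proof}

\section{Lower bounds on the displacement and on the mobility.}\label{sec-main}

We now state the results announced in \eqref{announce}. None of them requires any condition on the strength of the coupling or on $\beta\in(0,\infty)$.

\begin{theorem}[Spreading with a Debye cutoff]\label{thmD}
In case (D) there are $c>0$ and $T_0<\infty$ such that
$$
\overline M(T)\ge c\,T^{4/(d+2)}\qquad\text{for all }T\ge T_0 .
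$$
\end{theorem}

\begin{corollary}[The mobility in low dimensions]\label{corGK}
In case (D) we have $\mathcal D(\eta)\ge c\,\eta^{(d-2)/(d+2)}$ for small $\eta>0$. In particular, $\liminf_{\eta\downarrow0}\mathcal D(\eta)>0$ if $d=2$, and $\mathcal D(\eta)\ge c\,\eta^{-1/3}\to\infty$ if $d=1$.
\end{corollary}

\begin{theorem}[Delocalization of the Fr\"ohlich Polaron]\label{thmF}
In case (F), for every $\alpha>0$ and every $\gamma<2/5$, there are $c>0$ and $T_0<\infty$, both independent of $\Lambda$, such that
$$
\overline M(T)\ge c\,T^\gamma\qquad\text{for all }T\ge T_0\text{ and }\Lambda\ge1 .
$$
\end{theorem}

\begin{theorem}[Spreading with positive probability]\label{thmP}
Let $r(T)=(T/\log T)^{2/(d+2)}$ in case (D). In case (F), let $r(T)=T^{\gamma/2}$ with $0<\gamma<2/5$. There are $c>0$ and $T_0<\infty$, independent of $\Lambda$ in case (F), such that
$$
\liminf_{L\to\infty}\frac1T\int_0^T\mu_t\big(|y|\ge c\,r(T)\big)\,\d t\ge c\qquad\text{for all }T\ge T_0 .
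$$
\end{theorem}

\subsection{The time needed to leave a ball.}
All four statements follow from one alternative. We write $\bar\delta$ and $\bar\kappa$ for the averages of $\delta_t$ and $\kappa_t$ over $0\le t\le T$.

\begin{theorem}\label{thm-alt}
There are constants $c_1\in(0,1)$ and $C_1,R_0<\infty$ with the following property. Let $R\ge R_0$, let $K$ be given by \eqref{K}, and let $L$ be large. Then for every $T>0$,
$$
\text{either}\qquad\bar\delta\ge c_1\qquad\text{or}\qquad T\le C_1(RK)^{1+d/2}\,(1+\bar\kappa).
$$
\end{theorem}

\begin{proof}
By \eqref{modes}, Corollary \ref{cor-pressure} and \eqref{phi},
$$
\frac{\d}{\d t}\,\sigma_t(\Pi)\ge\frac1\beta\,(R/L)^d\sum_q(Rq_1)^2\,\widehat w(Rq)^2-C\big(\delta_t+R^{-1}\big).
$$
As $L\to\infty$, the first term converges to $2c_0:=\beta^{-1}(2\pi)^{-d}\int k_1^2\,\widehat w(k)^2\,\d k>0$. So it exceeds $c_0$ for large $L$. We integrate from $0$ to $t$ and then average over $t\in[0,T]$, which gives
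$$
\frac1T\int_0^T\big(\sigma_t(\Pi)-\sigma_0(\Pi)\big)\,\d t\ge\frac{c_0T}2-CT\big(\bar\delta+R^{-1}\big).
$$
If $c_1$ is small, $R_0$ is large and $\bar\delta<c_1$, the right side is at least $c_0T/4$. By Theorem \ref{thm-entropy}, the left side is at most $C(RK)^{1+d/2}(1+\bar\kappa+\kappa_0)$. Finally, $\kappa_0\le C$ by \eqref{disp}.
\end{proof}

\subsection{Proofs of Theorems \ref{thmD}, \ref{thmF}, \ref{thmP} and Corollary \ref{corGK}.}

\begin{proof}[Proof of Theorems \ref{thmD} and \ref{thmF}]
For large $T$, choose $R$ so that $C_1(RK)^{1+d/2}=T/2$. By Theorem \ref{thm-alt}, for large $L$ we have $\bar\delta\ge c_1$ or $\bar\kappa\ge1$. By \eqref{disp}, both $\delta_t$ and $\kappa_t$ are at most $(M_L(t)^{1/2}+C)/R$. In either case, therefore,
$$
\Big(\frac1T\int_0^TM_L(t)\,\d t\Big)^{1/2}\ge c_1R-C .
$$
Hence $\overline M(T)\ge c_1^2R^2/4$ when $T$ is large. In case (D) the number $K$ is fixed, so $R^2=cT^{4/(d+2)}$. In case (F) we have $(RK)^{5/2}=R^{5(\theta+2)/(2\theta)}$, so
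$$
R^2=c\,T^{4\theta/(5(\theta+2))}.
$$
The exponent tends to $2/5$ as $\theta\uparrow2$, and no constant depends on $\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corGK}]
Restricting the second integral in \eqref{GK} to $t\le1/\eta$ gives $\mathcal D(\eta)\ge\frac\eta{2d\e}\,\overline M(1/\eta)$. Now apply Theorem \ref{thmD}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmP}]
By stationarity and \eqref{st1}, $M_L(t)\le t^2\langle p^2\rangle\le Ct^2$. So Jensen's inequality and \eqref{disp} give $1+\bar\kappa\le C_2\log T$ for $T\ge2$. Choose $R$ so that $C_1C_2(RK)^{1+d/2}\log T=T/2$. Then the second alternative in Theorem \ref{thm-alt} fails, and $\bar\delta\ge c_1$. Since
$$
\delta_t^2\le c_1^2/4+\mu_t\big(|y|\ge c_1R/2\big),
$$
the time average of the last probability is at least $3c_1^2/4$. It remains to note that $R\ge c\,r(T)$. In case (F) this holds once $\theta$ is chosen with $4\theta/(5(\theta+2))>\gamma$.
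\end{proof}

\section{Outlook: phonon drag and self-repelling motion.}\label{sec-outlook}

This section is heuristic. On large scales, the conservation law that we used reads $\partial_t\pi=-\beta^{-1}\nabla n$, where $n$ is the density of the electron and $\pi$ is the momentum density of the field. The electron therefore leaves behind a momentum field proportional to minus the gradient of its local time. Since the phonons do not move, this field stays where it is. A field with nonzero momentum density in turn drags the electron along. Thus the thermal Polaron should behave like a diffusion that is repelled by its own past. This is the opposite of the picture in imaginary time, where the path attracts itself.

Such processes form the universality class of the true self-avoiding walk of Amit, Parisi and Peliti \cite{APP83}; see \cite{TW98,TTV12} for rigorous results. The mean square displacement in that class is expected to grow like $t^{4/3}$ for $d=1$, like $t$ times a power of $\log t$ for $d=2$, and like $t$ for $d\ge3$. We conjecture the same in case (D), for nonzero couplings of Fr\"ohlich type. Theorem \ref{thmD} would then be sharp for $d=1$, and sharp up to a logarithm for $d=2$. A Boltzmann equation for the electron alone cannot see this effect, because it keeps the phonons in equilibrium.

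The loss for $d=3$ has a clear source. Theorem \ref{thm-entropy} charges for the fluctuations of all $R^d$ cells of the ball, while in time $T$ the electron should visit only about $T$ of them. If $R^d$ could be replaced by $T$, then \eqref{heur1} and \eqref{heur2} would give $T\lesssim R\sqrt T$, and hence a positive mobility in every dimension.

\section{Appendix}

We prove \eqref{st1}, \eqref{st2} and \eqref{st3} in case (F). Fix $\Lambda$ and let $L\to\infty$. The function $\int_\Gamma v^2\e^{ik\cdot x}\d k$ converges boundedly and locally uniformly to
$$
V(x)=\int_{\R^3}v(k)^2\,\e^{ik\cdot x}\,\d k=\alpha\,\big(|\cdot|^{-1}*\psi_\Lambda\big)(x).
$$
Here $\psi_\Lambda=\Lambda^3\psi(\Lambda\,\cdot)$, and $\psi$ is the Schwartz function with Fourier transform $\zeta^2$. Hence $\e^{\cS}$ converges boundedly, $\chi_s(k)$ converges uniformly in $s$ and $k$, and the Riemann sums in \eqref{st2} and \eqref{st3} converge.

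It therefore suffices to prove bounds that are uniform in $\Lambda$ for the limiting action
$$
\cS(\omega)=\frac12\iint W(u-u')\,V(\omega_u-\omega_{u'})\,\d u\,\d u',
$$
with loops based at $0$ and with $\int_\Gamma$ replaced by $\int_{\R^3}$. We still have $\cS\ge0$ and $\chi_s\ge0$. Also $|V(x)|\le C/|x|$ and $\|\psi_\Lambda\|_1=\|\psi\|_1$.

\begin{lemma}\label{lem-exp}
Let $X=\int_0^\beta\!\int_0^\beta|\omega_u-\omega_{u'}|^{-1}\d u\,\d u'$. For every $b>0$,
$$
\E[\e^{bX}]<\infty\qquad\text{and}\qquad\sup_{0<s<\beta}\E\big[\e^{bX}\,\big|\,\omega_s=0\big]<\infty .
$$
\end{lemma}

\begin{proof}
Consider a Brownian bridge of duration $\tau\le\beta$ with arbitrary endpoints. Given its past up to time $u_0$, its position at time $u$ is Gaussian with inverse variance $(u-u_0)^{-1}+(\tau-u)^{-1}$. So, for any $z\in\R^3$, the conditional expectation of $\int_{u_0}^{u_1}|\omega_u-z|^{-1}\d u$ is at most $C\sqrt{u_1-u_0}$. By Khasminskii's lemma on short intervals and the Markov property, all exponential moments of $\int_0^\tau|\omega_u-z|^{-1}\d u$ are bounded, uniformly in $\tau$, $z$ and the endpoints.

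Now apply Jensen's inequality to the integral over $u'$ in $X$, and condition on $\omega_{u'}$. The loop splits into at most three independent bridges, and the previous bound applies to each.
\end{proof}

Since $\cS\le CX$, the bound on $\langle p^2\rangle$ follows from \eqref{PB}. Since $\E[\e^{\cS}]\ge1$ and $\E[\e^{2\cS}]\le C$, we have $\widehat\E|F|\le C(\E F^2)^{1/2}$ for any random variable $F$. This gives the rest of \eqref{st1}. It also gives
$$
\int_{\R^3}|k|^{-2}\chi_s(k)\,\d k=2\pi^2\,\widehat\E\,|\omega_s-\omega_0|^{-1}\le C\,\ell(s)^{-1/2},
$$
which proves \eqref{st2}. The last estimate, \eqref{st3}, follows from the next lemma, because $\ell(s)^{2-5/2}$ is integrable.

\begin{lemma}\label{lem-tail}
For $1<\theta<2$, $0<s<\beta$ and $K\ge1$,
$$
\int_{|k|\ge K}\chi_s(k)\,\d k\le C\,\ell(s)^{-5/2}K^{-\theta}.
$$
\end{lemma}

\begin{proof}
Write $\ell=\ell(s)$. Under $\P$, the point $\omega_s$ has a Gaussian density $\mathsf g$ with variance between $\ell/2$ and $\ell$. Given $\omega_s=x$, the loop is $\omega^0+x\,m$. Here $\omega^0$ consists of two independent loops, on the arcs $[0,s]$ and $[s,\beta]$. The function $m$ is linear on each arc, with $m(0)=m(\beta)=0$ and $m(s)=1$. So under $\widehat\P$ the density of $\omega_s$ is
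$$
P(x)=\mathsf g(x)\,\E\big[\e^{\cS(\omega^0+xm)}\big]\big/\,\E[\e^{\cS}].
$$
It is bounded and continuous, and its Fourier transform $\chi_s$ is nonnegative. Hence Fourier inversion applies.

Put $\varepsilon=2/K$, and let a bar denote the average over the sphere $|x|=\varepsilon$. Then
\begin{equation}\label{sphere}
P(0)-\overline P=(2\pi)^{-3}\int\chi_s(k)\Big(1-\frac{\sin\varepsilon|k|}{\varepsilon|k|}\Big)\d k\ge\frac{(2\pi)^{-3}}2\int_{|k|\ge K}\chi_s(k)\,\d k .
\end{equation}
Let $\Delta=\cS(\omega^0)-\overline{\cS(\omega^0+xm)}$. By convexity, the spherical average of $\e^{\cS(\omega^0+xm)}$ is at least $\e^{\cS(\omega^0)}(1-\Delta)$. Choose $b\in(1,3/2)$ with $3/b=1+\theta$. By H\"older's inequality, Lemma \ref{lem-exp} and $\E[\e^{\cS}]\ge1$,
\begin{equation}\label{convex}
P(0)-\overline P\le C\ell^{-5/2}\varepsilon^2+C\ell^{-3/2}\,\|\Delta\|_{L^b}.
\end{equation}

By Newton's theorem, the average of $|y|^{-1}$ over a sphere of radius $\varrho$ centered at $y$ is $|y|^{-1}-n_\varrho(y)$, where $n_\varrho(y)=(|y|^{-1}-\varrho^{-1})_+$. Therefore
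$$
\Delta=\frac\alpha2\iint W(u-u')\,(n_{\varrho}*\psi_\Lambda)(\omega^0_u-\omega^0_{u'})\,\d u\,\d u',\qquad\varrho=\varepsilon\,|m(u)-m(u')| .
$$
We have $\|n_\varrho*\psi_\Lambda\|_{L^b(\R^3)}\le C\varrho^{\theta}$. The increment $\omega^0_u-\omega^0_{u'}$ is Gaussian, say with variance $\Sigma(u,u')$, so its density is at most $C\Sigma^{-3/2}$. By Minkowski's inequality,
\begin{equation}\label{mink}
\|\Delta\|_{L^b}\le C\varepsilon^\theta\iint|m(u)-m(u')|^\theta\,\Sigma(u,u')^{-(1+\theta)/2}\,\d u\,\d u' .
\end{equation}

The last integral is bounded uniformly in $s$. If $u$ and $u'$ lie on the same arc, of length $\tau$, put $y=|u-u'|/\tau$. Then $|m(u)-m(u')|=y$ and $\Sigma=\tau y(1-y)$, so that arc contributes
$$
2\,\tau^{(3-\theta)/2}\int_0^1y^{(\theta-1)/2}(1-y)^{(1-\theta)/2}\,\d y\le C .
$$
If they lie on different arcs, let $t$ and $t'$ be their distances to the set $\{0,s,\beta\}$. Then $\Sigma\ge(t+t')/2$, and $(t+t')^{-(1+\theta)/2}$ is integrable on $[0,\beta]^2$. Combining \eqref{sphere}, \eqref{convex} and \eqref{mink}, and using $\varepsilon\le2$ and $\ell\le\beta$, proves the lemma.
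\end{proof}

\end{document}
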